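\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{nota}[teor]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\OO{\mathcal O}
\def\G{\mathcal G}
\def\B{\mathcal B}
\def\a{\alpha}
\def\b{\beta}
\def\d{\partial}
\def\db{\bar\partial}

\begin{document}

\title[The formal principle for curves of finite Ueda type]{Borel analysis along the normal bundle and the formal principle for curves of finite Ueda type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when Grauert's formal principle holds for a smooth compact curve of genus at least two, with self-intersection zero and finite Ueda type, in a complex surface. It fails exactly when the normal bundle is torsion and the covering that trivializes it is formally the suspension of a cyclic group of germs tangent to the identity. In all other cases every formal isomorphism converges. No arithmetic condition on the normal bundle is required.
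\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth connected compact curve in a smooth complex surface $X$, and let $N$ be its normal bundle. The germ $(X,Y)$ satisfies the \emph{formal principle} if every germ $(X',Y')$ with an isomorphic formal completion is biholomorphic to it. This is true when $\deg N<0$, by Grauert \cite{Gr}, and when $\deg N>0$, see Commichau--Grauert \cite{CG}.

In degree zero the principle can fail, as Arnold \cite{Ar} discovered for elliptic curves. Ueda \cite{Ue} divided these neighborhoods into two classes. Those of \emph{infinite type} carry a formal foliation with unitary linear holonomy. Their study is governed by small divisors \cite{Ar,Ue,GS}, and we do not treat them here. All the others are of \emph{finite type}, which is the generic situation in genus at least two.

For elliptic curves of finite type, Loray, Thom and Touzet \cite{LTT} proved that the formal principle always fails, and Loray, Touzet and Voronin \cite{LTV} described the analytic moduli. Less is known in higher genus. For trivial $N$, Thom \cite{Th} obtained the formal classification under a genericity assumption, as well as the analytic classification of generic neighborhoods endowed with two convergent foliations. Again for trivial $N$, Pereira and Thom \cite{PT} showed that the formal completion determines the birational class of the surface among \emph{projective} surfaces. These results rely on convergent foliations or on meromorphic functions, which a germ need not have. To our knowledge, the formal principle for a general germ of finite type has remained open.

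In this paper we answer the question for all neighborhoods of finite type and genus at least two. The answer involves the following models. Given an integer $k\geq1$, a number $\lambda\in\C$ and a nonzero class $n=(n_{\a\b})\in H^1(Y,\Z)$ on a covering $(Y_\a)$ of $Y$, glue the products $Y_\a\times(\C,0)$, with fibre coordinates $s_\a=s_\b+O(s_\b^2)$, by the rule
\begin{equation}\label{model}
s_\a^{-k}+\lambda\log s_\a=s_\b^{-k}+\lambda\log s_\b+2\pi i\,n_{\a\b}.
\end{equation}
We denote the result by $X_{k,\lambda,n}$. It is the suspension of a cyclic group of germs tangent to the identity. Theorem \ref{main} states that \emph{the formal principle fails if and only if $N$ is torsion and the covering of $X$ that trivializes $N$ is formally one of these models, and that otherwise every formal isomorphism converges.} In particular, the principle holds for every non-torsion $N$, however well it is approximated by torsion bundles. This dichotomy is analogous to the one of Cerveau and Moussu \cite{CeM} for non-abelian groups of germs of diffeomorphisms of $(\C,0)$, from which we borrow the word \emph{exceptional}.

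Our starting point is an idea of Carrillo \cite{Ca}. He takes Borel transforms along the orbits of a one-parameter group of dilations, some of whose weights may vanish. A singular vector field tangent to the orbits becomes a multiplication operator, the singular directions of a formal solution are read from a matrix pencil, and a series without singular directions converges. We apply this scheme to the dilations of $N$, which have weight zero along $Y$. The Cauchy--Riemann operator of $X$ then yields the pencil $\db+\zeta u$ on the curve, where $u$ represents the Ueda class. We show that a singularity in the Borel plane forces $X$ to be exceptional. The convolution equation gives no exponential bound in our setting, so the Tauberian step needs a different argument. We obtain it from the pseudoconcavity of $X$, through a weighted $L^2$ estimate and a Newton iteration.

Section \ref{one} collects the facts we need in one variable, and Section \ref{geo} describes the geometry of a neighborhood of finite type. Section \ref{borel} contains the Borel analysis and Section \ref{taub} the $L^2$ estimate. The main theorem is proved in Section \ref{fp}.

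\section{Gevrey series and the Borel transform in one variable}\label{one}

Fix an integer $k\geq1$ and put $\delta=\frac1k t^{k+1}\d_t$. Throughout, $\theta:\R\to[0,1]$ is a fixed smooth nondecreasing function, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

Let $H$ be a complex Banach space. The \emph{Borel transform} of $v=\sum v_nt^n\in H[[t]]$ is
$$\B v(\zeta)=\sum_{n\geq1}\frac{v_n}{\Gamma(n/k)}\,\zeta^{n/k-1},$$
where $\zeta$ varies on the Riemann surface of $\zeta^{1/k}$. It satisfies $\B(\delta v)=\zeta\,\B v$, and it turns products of series without constant term into convolutions. For $c>0$, let $\G_c(H)$ be the space of series whose Borel transform converges for $0<|\zeta|<c$. It is stable under $\delta$ and under multiplication by convergent series. The union of these spaces is the space of $1/k$--Gevrey series. We say that $v\in\G_c(H)$ is \emph{regular at} $\zeta_0$, $|\zeta_0|=c$, if $\B v$ extends holomorphically to a neighborhood of $\zeta_0$.

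We will use two classical facts, see \cite{Ba,RS}.
\begin{enumerate}
\item[(A)] If $\mathcal F$ is holomorphic, $\mathcal F(0,0)=0$ and $\d_b\mathcal F(0,0)\neq0$, the formal solution $b\in t\C[[t]]$ of $\delta b=\mathcal F(t,b)$ is $1/k$--Gevrey.
\item[(B)] Let $f$ be holomorphic and asymptotic to $0$ on a sector of opening larger than $2\pi$. If its two determinations differ by $O(e^{-c|t|^{-k}})$ for some $c>0$, then $f=0$. This is the Ramis--Sibuya theorem followed by Watson's lemma.
\end{enumerate}

A function is called \emph{$c$--flat} if it is $O(e^{-c'|t|^{-k}})$ as $t\to0$, for every $c'<c$. The next lemma is a form of Dyn'kin's pseudoanalytic extension \cite{Dy}. We include the proof because the value of $c$ matters.

\begin{lema}\label{dynkin}
\begin{enumerate}
\item Let $f$ be a continuous $H$--valued function near $0\in\C$ whose distributional derivative $\d_{\bar t}f$ is continuous and $c$--flat. Then $f$ has an asymptotic expansion in $\G_c(H)$. If this expansion vanishes, $f$ is $c$--flat.
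\item If $v\in\G_c(H)$, then $\tilde v(t)=\sum_n\theta(kc|t|^{-k}-n)\,v_nt^n$ is smooth near $0$ and has Taylor series $v$. Moreover, $\d_{\bar t}\tilde v$ and all its derivatives are $c$--flat.
\end{enumerate}
\end{lema}

\begin{proof}
(1) After a cutoff, $f(t)=\frac1\pi\int \d_{\bar s}f(s)(t-s)^{-1}$, the integral being taken with respect to area. Insert
$$\frac1{t-s}=-\sum_{j<n}\frac{t^j}{s^{j+1}}+\frac{(t/s)^n}{t-s},$$
and use $\sup_s|s|^{-n}e^{-c'|s|^{-k}}=(n/(kc'e))^{n/k}$. By Stirling's formula the expansion is in $\G_c(H)$. The remainder of order $n$ is at most $C|t|^n(n/(kc'e))^{n/k}$, and the choice $n=\lfloor kc'|t|^{-k}\rfloor$ gives the last claim.

(2) Put $q=n|t|^k/(kc)$. For every $\epsilon>0$ we have $\|v_nt^n\|\leq C_\epsilon e^{(\epsilon-1/k)n}q^{n/k}$. Only terms with $q\leq1$ occur in $\tilde v$, so those with $n\geq p$ add up to $O(|t|^p)$. Only terms with $0\leq kc|t|^{-k}-n\leq1$ occur in $\d_{\bar t}\tilde v$ and its derivatives, which are therefore $c$--flat. Smoothness at $0$ follows from the ellipticity of $\d_{\bar t}$.
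\end{proof}

The second lemma is the usual continuation argument for convolution equations, as in \cite{Br}. A left inverse of the pencil is enough for it.

\begin{lema}\label{volterra}
Let $H_1,H_0$ be Hilbert spaces, $v\in\G_c(H_1)$ and $|\zeta_0|=c$.
\begin{enumerate}
\item Let $K_0(t),K_1(t)$ be convergent series of bounded operators $H_1\to H_0$ such that $K_0(0)+\zeta_0K_1(0)$ is bounded below. If $f=K_0v+K_1\delta v$ is regular at $\zeta_0$, so is $v$.
\item If $t^lv$ is regular at $\zeta_0$ for some $l\geq1$, so is $v$.
\end{enumerate}
\end{lema}

\begin{proof}
We may assume $v_0=0$. In (1), $\varphi=\B v$ satisfies
$$(K_0(0)+\zeta K_1(0))\varphi(\zeta)+\int_0^\zeta\big(\B K_0(\zeta-\zeta')+\zeta'\B K_1(\zeta-\zeta')\big)\varphi(\zeta')\,d\zeta'=\B f(\zeta),$$
and the kernel is $O(|\zeta-\zeta'|^{1/k-1})$. Put $\zeta_1=(1-\epsilon)\zeta_0$, and let $\Sigma$ be the open disc with center $\zeta_0$ and radius $\epsilon c$. For small $\epsilon$ the pencil has a holomorphic left inverse on $\Sigma$, bounded independently of $\epsilon$.

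Split the integral at $\zeta_1$. The part over $[0,\zeta_1]$ is a bounded holomorphic function of $\zeta\in\Sigma$, since $\operatorname{Re}((\zeta-\zeta')/\zeta_0)>0$. The part over $[\zeta_1,\zeta]$ is an operator of norm $O(\epsilon^{1/k})$, both on bounded holomorphic functions on $\Sigma$ and on bounded continuous functions on any segment $(\zeta_1,\zeta_2]\subset(\zeta_1,\zeta_0)$. After applying the left inverse, the equation has a unique solution in each of these spaces. Hence the solution on $\Sigma$ agrees with $\varphi$ on $(\zeta_1,\zeta_0)$, and it is the required extension.

The same splitting shows that multiplication by $t$ preserves regularity. In (2), $t^{kl}v$ is thus regular, and $\B v$ is the $l$th derivative of $\B(t^{kl}v)$.
\end{proof}

\section{Neighborhoods of finite Ueda type}\label{geo}

In this section we fix coordinates, construct the metrics used later, and write the Cauchy--Riemann operator in a form suited to the Borel transform. From now on $Y$ has genus at least two and $\deg N=0$. We shrink $X$ around $Y$ whenever necessary.

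The bundle $N$ is unitary flat, with constant transition functions $\chi_{\a\b}$ and monodromy $\chi:\pi_1(Y)\to S^1$. The germ $(X,Y)$ has \emph{Ueda type} $k<\infty$ if it has a finite atlas $(z_\a,w_\a)$, with $Y=\{w_\a=0\}$ and $w_\a=\chi_{\a\b}w_\b+O(w_\b^{k+1})$, such that the holomorphic functions
$$u_{\a\b}=Z_\a-\chi_{\a\b}^{-k}Z_\b,\qquad Z_\a:=w_\a^{-k},$$
restrict on $Y$ to a nonzero class in $H^1(Y,N^{-k})$, the \emph{Ueda class}. The type and, up to a nonzero factor, the class depend only on the formal completion \cite{Ue}. We take the charts to meet $Y$ in discs with contractible intersections, and $\chi_{\a\b}=1$ if $N$ is trivial. The model $X_{k,\lambda,n}$ has type $k$ and Ueda class $2\pi i\,n$, because $H^1(Y,\R)\to H^1(Y,\OO)$ is injective.

If $N$ is torsion, $\ker\chi$ defines a finite unramified covering $(\tilde X,\tilde Y)$ of a tubular neighborhood of $Y$. It has trivial normal bundle, and it has the same type since pull-back is injective on cohomology.

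\begin{defi}
A germ $(X,Y)$ of finite type is \emph{exceptional} if $N$ is torsion and $(\tilde X,\tilde Y)$ is formally isomorphic to a model $X_{k,\lambda,n}$ over $\tilde Y$.
\end{defi}

\begin{nota}\label{cover}
Formal isomorphisms preserve $N$, so they lift to these coverings, and convergence is a local property. We may therefore assume, and we do so until the end of Section \ref{taub}, that $X$ has type $k$ and that \emph{$N$ is either trivial or non-torsion}.
\end{nota}

The vector fields $\d_{z_\a}$ and $\d_{Z_\a}=-\frac1kw_\a^{k+1}\d_{w_\a}$ are local frames of a holomorphic vector bundle $E$ on $X$, equal to $TX$ off $Y$. Since $\d z_\a/\d Z_\b=O(w_\b^{k+1})$, there is an exact sequence
\begin{equation}\label{ext}
0\to N^{-k}\to E|_Y\to TY\to0,
\end{equation}
where the subbundle is spanned by $\d_{Z_\a}$. On $X\setminus Y$ we use the charts $(z_\a,Z_\a)$, restricted to balls of a small fixed radius. All derivatives of their transition maps are bounded.

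The function $\psi$ in the next lemma is a variant of the one in \cite[Theorem 1]{Ue}. We need it to have exactly the critical growth $|w_\a|^{-k}$.

\begin{lema}\label{metrics}
On $X\setminus Y$ there are a K\"ahler form $\omega$, a Hermitian metric on $E$ and a smooth function $\psi$ with the following properties.
\begin{enumerate}
\item In the charts $(z_\a,Z_\a)$, the coefficients of $d\psi$, of both metrics and of their inverses are bounded, with all their derivatives. Moreover, $|w_\a|^k\psi\to1$ at $Y$.
\item $i\d\db\psi\geq c\,\psi^{-1-1/(2k)}\omega$ for some $c>0$.
\item At each point the curvature of $E$ is, up to $O(\psi^{-1-1/k})$, diagonal in an orthonormal basis, with seminegative $(1,1)$--forms as entries.
\end{enumerate}
\end{lema}

\begin{proof}
Here $O(w^j)$ denotes a smooth function on $X$ vanishing to order $j$ on $Y$. Note that $\d_{Z_\a}$ and $\d_{\bar Z_\a}$ send smooth functions to $O(w^{k+1})$.

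Let $\mathcal A$ be the sheaf on $Y$ of $N^{-k}$--valued expressions $\sum_{i+j\leq k}f_{ij}(z_\a)w_\a^i\bar w_\a^j$, modulo $O(w^{k+1})$, with holomorphic $f_{ij}$. Define $\mathcal A'$ and $\mathcal C$ in the same way, with antiholomorphic and with constant $f_{ij}$. These sheaves do not depend on the chart, and $\mathcal C$ is a direct sum of unitary local systems, indexed by $(i,j)$. For each such system $\Lambda$ we have the Hodge decomposition $H^1(Y,\Lambda)=H^1(Y,\OO(\Lambda))\oplus H^1(Y,\overline{\OO}(\Lambda))$. By induction on $i+j$, the map $H^1(\mathcal C)\to H^1(\mathcal A)\oplus H^1(\mathcal A')$ is onto.

Applying this to $([u_{\a\b}],0)$, we see that $(u_{\a\b})$ is the coboundary of a cochain $(f_\a+g_\a)$, with $f_\a$ in $\mathcal A$ and $g_\a$ in $\mathcal A'$. A partition of unity gives a smooth section $Z$ of the flat bundle $N^{-k}$ on $X\setminus Y$ with
$$Z=Z_\a-f_\a-g_\a+O(w^{k+1}).$$
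In the charts $(z_\a,Z_\a)$ it satisfies
\begin{equation}\label{Z}
\d\db Z=O(w^{k+1}),\quad \d Z=dZ_\a+b_\a dz_\a+O(w^{k+1}),\quad \d\bar Z=\vartheta+O(w).
\end{equation}
Here $b_\a=-\d_{z_\a}f_\a$ is holomorphic in $z_\a$, and $\vartheta=-d(\bar g_\a|_Y)$ is a holomorphic $1$--form on $Y$ with values in $N^k$. We have $\vartheta\neq0$, since otherwise $u_{\a\b}|_Y$ would be a holomorphic coboundary.

Let $\omega_0$ be a smooth closed real $(1,1)$--form on $X$ that restricts to the Poincar\'e form of $Y$. A multiple of a suitable curvature form of $K_X$ will do. In our charts $\omega_0=\rho\,i\,dz_\a\wedge d\bar z_\a+O(w^{k+1})$, with $\rho>0$ smooth on $X$. Put $\omega=\omega_0+i\d\db|Z|^2$, and give $E$ the metric with fundamental form $\omega_0+i\,\d Z\wedge\overline{\d Z}$. By (\ref{Z}), both satisfy (1). At a point where $w_\a=w_0$, the $2$--jet of the metric of $E$ differs by $O(|w_0|^{k+1})$ from that of
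$$\rho(z_\a,w_0)|dz_\a|^2+|dZ_\a+b_\a(z_\a,w_0)dz_\a|^2.$$
For the latter metric, $E$ is the holomorphic orthogonal sum of a seminegative line bundle and a flat one. This proves (3).

Finally, choose a smooth real function $\phi$ on $X$ such that $\phi|_Y$ is strictly subharmonic near the zeros of $\vartheta$. With $\epsilon=1/(2k)$ and $\epsilon'>0$, set
$$\psi=|Z|-|Z|^{1-\epsilon}+\epsilon'|Z|^{-1-\epsilon}\phi.$$
As a function on the plane, $|Z|-|Z|^{1-\epsilon}$ has bounded gradient and Hessian at least $c|Z|^{-1-\epsilon}$ near infinity. Thus (\ref{Z}) gives, with another constant $c>0$,
$$|Z|^{1+\epsilon}i\d\db\psi\geq c\,(i\,\d Z\wedge\overline{\d Z}+i\,\vartheta\wedge\bar\vartheta)+\epsilon'\phi_{z_\a\bar z_\a}\,i\,dz_\a\wedge d\bar z_\a-o(1)\,\omega.$$
For small $\epsilon'$ we obtain (2).
\end{proof}

We write $\Omega_r=\{\psi>r\}$. For large $r$, the sets $\Omega_r\cup Y$ form a basis of relatively compact neighborhoods of $Y$. We denote by $|f|_{p,r}$ the supremum of the H\"older $C^p$ norms of $f$ on the small balls of the charts $(z_\a,Z_\a)$ that are contained in $\Omega_r$.

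Next we fibre $X$ by holomorphic discs. Let $(\theta_\a)$ be a partition of unity on $Y$ and $\varsigma$ a smooth section of $N^{-k}$. For $y\in Y$ and $p\in X$ close to $y$, define $\xi\in T_yY$ and $\tau\in N_y$ by
\begin{equation}\label{charts}
\xi=\sum_\a\theta_\a(y)(z_\a(p)-z_\a(y))\d_{z_\a},\qquad \tau^{-k}=\varsigma(y)+\sum_\a\theta_\a(y)Z_\a(p).
\end{equation}
The second sum is taken in $N_y^{-k}$, and we choose the root $\tau=w_\a+O(w_\a^{k+1})$. Then $(\xi,\tau)$ is a holomorphic chart centered at $y$, depending smoothly on $y$. Writing $y$ also for $z_\a(y)$, we have
\begin{equation}\label{inverse}
z_\a=y+\Xi_\a(y,\xi,\tau),\qquad Z_\a=\tau^{-k}+\Upsilon_\a(y,\xi,\tau),
\end{equation}
where $\Xi_\a,\Upsilon_\a$ are smooth in $y$ and holomorphic in $(\xi,\tau)$, and $\Xi_\a(y,\xi,0)=\xi+O(\xi^2)$. The form $u=\db\Upsilon_\a(y,0,0)$ is a Dolbeault representative of the Ueda class. We choose $\varsigma$ so that $u$ is harmonic, hence closed.

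We identify $X$ smoothly with a neighborhood of the zero section of $N$, sending $t\in N_y$ to the point with $\xi=0$ and $\tau=t$. By (\ref{inverse}), the equations $Lz_\a=LZ_\a=0$ determine a unique vector field
\begin{equation}\label{L}
L=\d_{\bar y}+\nu(y,t)\d_y+m(y,t)\delta .
\end{equation}
Its coefficients are holomorphic in $t$, with $\nu(y,0)=0$ and $m(y,0)d\bar y=u$. The commuting fields $\d_{\bar t}$ and $L$ span $T^{0,1}X$, and $d\bar y\otimes L$ is globally defined. We will omit the factor $d\bar y$.

Patching local holomorphic frames by means of the $\theta_\a(y)$, we identify $E$ with the pull-back of $E|_Y$, holomorphically on each disc. The operator $\db$ of $E$ then has the two components $\d_{\bar t}$ and $D$, where $D-L$ is locally a matrix, holomorphic in $t$ and vanishing at $t=0$.

\section{Borel analysis along the normal bundle}\label{borel}

We now study the equation $Dv=f$ in the Borel plane. We then show that formal isomorphisms are of Gevrey class.

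Let $M$ be the unit circle bundle of $N$ if $N$ is non-torsion, and a flat unit section if $N$ is trivial. The flat connection foliates $M$ by coverings of $Y$. Through the dilations $(p,t)\mapsto tp$, a function on $N$ becomes a function of one variable $t$ with values in functions on $M$. Let $H_0$ be the space of $L^2$ sections over $M$ of the pull-back of $\Lambda^{0,1}Y\otimes E|_Y$. Let $H_1$ be the space of $L^2$ sections of the pull-back of $E|_Y$ whose leafwise derivatives are in $L^2$. On $M$ the form $u$ is scalar valued, and by (\ref{L})
$$D=K_0(t)+m(t)\delta,\qquad P(\zeta):=K_0(0)+\zeta m(0)=\db+\zeta u,$$
where $K_0$ and $m$ are convergent series of operators $H_1\to H_0$.

\begin{lema}\label{pencil}
Let $\zeta\neq0$, and assume that $P(\zeta)$ is not bounded below. Then $N$ is trivial, $P(\zeta)$ has closed range, and its kernel is spanned by a nowhere vanishing section $e_0$ of the subbundle in (\ref{ext}). Moreover, $ue_0$ is not in the range.
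\end{lema}

\begin{proof}
On the two line bundles in (\ref{ext}), add the closed imaginary form $\zeta u-\overline{\zeta u}$ to the Poincar\'e and to the flat connection. We get unitary leafwise connections $\nabla_\zeta$ with unchanged curvature and with $(0,1)$--part $P(\zeta)$. Integration by parts on $M$ gives, for sections $\xi$ of $TY$ and $\eta$ of $N^{-k}$,
\begin{equation}\label{bochner}
2\|P(\zeta)\xi\|^2\geq\|\nabla_\zeta\xi\|^2+c\|\xi\|^2,\qquad 2\|P(\zeta)\eta\|^2=\|\nabla_\zeta\eta\|^2.
\end{equation}

Suppose $N$ is non-torsion. Since $P(\zeta)$ is triangular with respect to (\ref{ext}), we reach a contradiction once we prove $\|\eta\|\leq C\|\nabla_\zeta\eta\|$. On the universal covering $\mathbb D$ of $Y$ write $u=dI$, so that $I\circ\gamma=\chi(\gamma)^{-k}I+b(\gamma)$ for $\gamma\in\pi_1(Y)$. The group $b(\ker\chi)\subset\C$ is not zero. Otherwise these affine maps would form an abelian group containing a nontrivial rotation. They would have a common fixed point $I_0$, and $I-I_0$ would be a global primitive of $u$. By conjugation, $b(\ker\chi)$ is invariant under the infinite group of rotations $\chi^k(\pi_1(Y))$. It is therefore dense in $\C$.

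Lift $\eta$ to a function of $(y,\sigma)\in\mathbb D\times S^1$ and put $f=e^{2i\operatorname{Im}(\zeta\sigma^kI)}\eta$. Then $|d_yf|=|\nabla_\zeta\eta|$, and
$$f(\gamma y,\sigma)=e^{2i\operatorname{Im}(\zeta\sigma^kb(\gamma))}f(y,\sigma),\qquad\gamma\in\ker\chi.$$
By density and compactness, there are finitely many $\gamma_j\in\ker\chi$ such that $\sum_j|e^{2i\operatorname{Im}(\zeta\sigma^kb(\gamma_j))}-1|^2\geq c>0$ for all $\sigma$. Apply Poincar\'e's inequality to $f(\cdot,\sigma)$ on a disc containing a fundamental domain and its images under the $\gamma_j$, and integrate in $\sigma$. This gives the required bound.

Hence $N$ is trivial and $P(\zeta)$ is an elliptic operator on $Y$, with closed range and nonzero kernel. By (\ref{bochner}), the kernel consists of $\nabla_\zeta$--flat sections of the subbundle. If $P(\zeta)v=ue_0$, then (\ref{bochner}) shows that $v=fe_0$ for a function $f$. Thus $\db f=u$, which is impossible.
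\end{proof}

The next proposition is the only place where the models (\ref{model}) arise.

\begin{prop}\label{continuation}
Assume $X$ is not exceptional. If $v\in H_1[[t]]$ is $1/k$--Gevrey and $Dv\in\G_{c'}(H_0)$, then $v\in\G_{c'}(H_1)$.
\end{prop}

\begin{proof}
Suppose that the radius of convergence $c>0$ of $\B v$ is less than $c'$. It suffices to show that $v$ is regular at each $\zeta_0$ with $|\zeta_0|=c$. If $P(\zeta_0)$ is bounded below, this is Lemma \ref{volterra}. Otherwise $N$ is trivial, and Lemma \ref{pencil} gives decompositions into closed subspaces
$$H_1=H'\oplus\C e_0,\qquad H_0=P(\zeta_0)H'\oplus\C ue_0\oplus H''.$$
There are unique series $e\in e_0+tH'[[t]]$ and $\kappa\in\zeta_0+t\C[[t]]$ such that
$$De+\kappa me\in tH''[[t]].$$
Indeed, the coefficient of $t^n$ on the left is $P(\zeta_0)e_n+\kappa_nue_0$ plus terms involving lower indices. We distinguish two cases.

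\emph{Case 1: $De+\kappa me\neq0$.} Let $l$ be its order, and replace $e$ and $\kappa$ by their truncations of degree $l$. Then $De+\kappa me=t^l\varrho(t)$, where $\varrho$ converges and $\varrho(0)\in H''\setminus\{0\}$. Write $v=v'+fe$ with $v'\in\G_c(H')$ and $f\in\G_c(\C)$. By Leibniz's rule,
$$Dv=Dv'+f_1\,me+f_2\,\varrho,\qquad f_1=\delta f-\kappa f,\quad f_2=t^lf.$$
We regard this as an equation for $(v',f_1,f_2)\in\G_c(H'\oplus\C^2)$. Its pencil at $\zeta_0$ is
$$(v',f_1,f_2)\longmapsto P(\zeta_0)v'+f_1ue_0+f_2\varrho(0),$$
which is bounded below. By Lemma \ref{volterra}, $v'$ and $f_2$ are regular at $\zeta_0$. Hence so are $f$ and $v$.

\emph{Case 2: $De+\kappa me=0$.} We show that $X$ is then exceptional. The coefficients of $e$ are smooth, by ellipticity. Let $W(t)=\zeta_0t^{-k}+\cdots+\lambda\log t+\cdots$ be a formal solution of $\delta W=-\kappa$. Since $w_\a=t+O(t^{k+1})$, the difference $W(w_\a)-W(t)$ is a power series in $t$, and $L$ maps it to $\kappa m$. Therefore
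$$V_\a=\exp\big(W(w_\a)-W(t)\big)\,e$$
satisfies $DV_\a=0$. The lowest coefficient of any formal solution of this equation is holomorphic. Subtracting holomorphic sections order by order, we see that $V_\a=p_\a\d_{z_\a}+q_\a\d_{Z_\a}$, where $p_\a,q_\a$ are formal holomorphic functions. The function $q_\a$ is a unit, by Lemma \ref{pencil}. Moreover, $V_\a=\exp(\Delta_{\a\b})V_\b$, where $\Delta_{\a\b}=W(w_\a)-W(w_\b)$ is an additive cocycle of formal holomorphic functions.

If the least order $j$ of the $p_\a$ along $Y$ were at most $k$, their leading coefficients would form a nonzero section of $TY\otimes N^{-j}$ twisted by the degree zero bundle $(\exp\Delta_{\a\b}|_Y)$. This is impossible. Thus the fields $w_\a^{-k-1}V_\a$ define a regular formal foliation transverse to $Y$. Its first integrals give a formal retraction onto $Y$.

The field $V_\a$ raises the order along $Y$, and $V_\a(W(w_\a))=q_\a\kappa(w_\a)$ is a unit. Hence the equation
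$$V_\a(T_\a)+V_\a(W(w_\a))\,T_\a=1$$
has a unique formal solution, which is a unit. By uniqueness, $T_\b=\exp(\Delta_{\a\b})T_\a$. So the expressions $W(w_\a)+\log T_\a$ differ by $2\pi i\,n_{\a\b}$, for an integral cocycle $n$. The implicit function theorem gives formal functions $s_\a=w_\a+O(w_\a^2)$ with
$$\zeta_0s_\a^{-k}+\lambda\log s_\a=W(w_\a)+\log T_\a.$$
After multiplication by a constant they satisfy (\ref{model}). The class of $n$ is nonzero, since $X$ is not formally a product. Together with the retraction, the $s_\a$ identify $X$ formally with $X_{k,\lambda,n}$. This contradicts the hypothesis.
\end{proof}

We will use this result in the following geometric form, which carries no estimates.

\begin{prop}\label{finite}
Assume $X$ is not exceptional. Let $g$ be a smooth $E$--valued $(0,1)$--form on $\Omega_R$ such that $|g|_{1,r}=O(e^{-Ar})$ and $|\db g|_{0,r}=O(e^{-2Ar})$ for $r\geq R$, where $A>0$. Then there is a $C^1$ section $v$ of $E$ on $\Omega_R$ such that $e^{a\psi}v$ and $e^{2a\psi}(g-\db v)$ are in $L^2(\Omega_R)$, for all $a<A$.
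\end{prop}

\begin{proof}
Only the behavior near $Y$ matters, so we may cut off $g$, and later $v$. Passing from the charts $(z_\a,Z_\a)$ to $(y,t)$ only costs powers of $|t|$, and $\psi\sim|t|^{-k}$.

Put $g_1=g(\d_{\bar t})$ and $g_2=g(L)$. Let $v_1$ be the Cauchy transform of $g_1$ along the fibres of $N$. It is of class $C^1$, its first derivatives are the Cauchy transforms of those of $g_1$, and $\d_{\bar t}v_1=g_1$. By Lemma \ref{dynkin} it has an expansion $\hat v\in\G_A(H_1)$, whose coefficients are $C^1$ sections of the bundles $E|_Y\otimes N^{-n}$. The function $f=g_2-Dv_1$ has expansion $-D\hat v$, and
$$\d_{\bar t}f=\d_{\bar t}g_2-Dg_1=\db g(\d_{\bar t},L)$$
is $2A$--flat. Thus $D\hat v\in\G_{2A}(H_0)$, and Proposition \ref{continuation} gives $\hat v\in\G_{2A}(H_1)$.

Let $v_2$ be the extension of $\hat v$ given by Lemma \ref{dynkin} (2) with $c=2A$, and put $v=v_1-v_2$. Its expansion vanishes, so it is $A$--flat. The components of $g-\db v$ are $\d_{\bar t}v_2$ and $f+Dv_2$. The first is $2A$--flat. The second has zero expansion and a $2A$--flat $\bar t$--derivative, so it is $2A$--flat with values in $H_0$. Integration in $t$ ends the proof.
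\end{proof}

If $\Phi$ is a map between complex surfaces with $\d\Phi$ invertible, its \emph{Beltrami form} $\mu$ is defined by $\db\Phi=\d\Phi\circ\mu$. It satisfies the integrability condition $\db\mu=\frac12[\mu,\mu]$. On $X\setminus Y$ it is an $E$--valued $(0,1)$--form.

\begin{prop}\label{gevrey}
Let $\hat\Phi$ be a formal isomorphism from $(X,Y)$ to $(X',Y')$. There is a $C^3$ diffeomorphism $\Phi_0$ between neighborhoods of $Y$ and $Y'$, smooth off $Y$ and asymptotic to $\hat\Phi$, whose Beltrami form satisfies $|\mu_0|_{2,r}=O(e^{-A_0r})$ for some $A_0>0$.
\end{prop}

\begin{proof}
Identify $Y'$ with $Y$. Truncating $\hat\Phi$ in each chart, we get an atlas of $X'$ in which $\hat\Phi$ is the identity modulo $w_\a^{k+2}$. Form the charts (\ref{charts}) of $X'$ with the same $\theta_\a$ and $\varsigma$. Let $(\xi,\tau)$ be the coordinates of $\hat\Phi(y,t)$ in the chart centered at $y$, and write
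$$\xi=\sum_{n\geq1}\xi_nt^n,\qquad \tau=t(1+t^k\eta)^{-1/k},\qquad\eta=\sum_{n\geq1}\eta_nt^n.$$
Here $\xi_n$ and $\eta_n$ are smooth sections of $TY\otimes N^{-n}$ and $N^{-n-k}$. The field $L$ annihilates the two expressions (\ref{inverse}) for $X'$. Since $L\tau=-\frac1k\tau^{k+1}L(\tau^{-k})$ and $L(\tau^{-k})=L\eta-m$, these two equations can be solved in the form
\begin{equation}\label{system}
L\xi=F_1(y,t,\xi,\tau),\qquad L\eta=F_2(y,t,\xi,\tau).
\end{equation}
The $F_j$ are smooth in $y$ and holomorphic in the other variables. We have $F_1(y,0,\xi,0)=O(\xi^2)$, because $\Xi_\a(y,\xi,0)=\xi+O(\xi^2)$, and $F_2(y,0,0,0)=0$, because $\eta=O(t)$.

Denote by $\|\cdot\|_{(j)}$ the Sobolev norm of order $j$ on $Y$, computed in unitary flat trivializations. Let $\Lambda$ be any power of $N$. For sections $f$ of $TY\otimes\Lambda$, $h$ of $\Lambda$ and $h'$ of $\Lambda\otimes N^{-k}$ we have, with $C$ independent of $\Lambda$,
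\begin{gather}
\|f\|_{(5)}\leq C\|\db f\|_{(4)},\qquad\|dh\|_{(4)}\leq C\|\db h\|_{(4)},\label{ell1}\\
\|h\|_{(5)}\leq C\big(\|\db h\|_{(4)}+\|uh+\db h'\|_{(4)}\big).\label{ell2}
\end{gather}
Indeed, (\ref{ell1}) follows from (\ref{bochner}) with $\zeta=0$ and local elliptic estimates. If (\ref{ell2}) failed, there would be $\Lambda_j,h_j,h_j'$ with $\|h_j\|_{(5)}=1$ and right side tending to $0$. Along a subsequence, the transition constants of $\Lambda_j$ converge, and $h_j$ tends to a nonzero holomorphic section $h$ of the limit bundle. So this bundle is trivial and $h$ is constant. If $N$ is trivial, $uh$ is exact because $\db$ has closed range. If $N$ is non-torsion, the $h_j'$ are bounded, since otherwise a normalized subsequence would tend to a nonzero holomorphic section of $N^{-k}$. Again $uh$ is exact. In both cases the Ueda class vanishes, a contradiction.

Put $\eta_j=0$ for $j\leq0$, and
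$$b_n=\|\xi_n\|_{(5)}+\|d\eta_n\|_{(4)}+n\|\eta_{n-k}\|_{(5)},\qquad b=\sum_{n\geq1}b_nt^n.$$
The Sobolev space of order $4$ is an algebra. In its norm, a multiple of $b$ majorizes $\xi$, $\d_y\xi$, $\d_y\eta$, $\delta\eta$ and $t^k\eta$, and $Ct/(1-Cb)$ majorizes $\tau$. Call a series \emph{admissible} if it is majorized by
\begin{equation}\label{major}
\frac{C}{1-Ct}\,\delta b+\mathcal F(t,b),
\end{equation}
for some $C>0$ and some convergent $\mathcal F$ in the ideal $(t,b^2)$ with nonnegative coefficients.

The first equation in (\ref{system}) reads $\db\xi=F_1-\nu\d_y\xi-m\delta\xi$. By (\ref{ell1}), $\sum\|\xi_n\|_{(5)}t^n$ is admissible. The second one reads
$$S:=\db\eta+u\,\delta\eta=F_2-\nu\d_y\eta-(m-u)\delta\eta,$$
so $\sum\|S_n\|_{(4)}t^n$ is admissible too. Now $S_n=\db\eta_n+\frac{n-k}{k}u\eta_{n-k}$. Applying (\ref{ell2}) and then (\ref{ell1}), we find
$$n\|\eta_{n-k}\|_{(5)}+\|d\eta_n\|_{(4)}\leq C\big((\delta b)_n+\|S_n\|_{(4)}\big).$$
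Hence $b$ is admissible. The $n$th coefficient of (\ref{major}) is a nondecreasing function of $b_1,\dots,b_{n-1}$. Thus $b$ is majorized by the formal solution of the corresponding equality, and it is $1/k$--Gevrey by (A).

By the Sobolev embedding, $\xi$ and $\eta$ belong to $\G_c(C^3)$ in each chart, for some $c>0$. Define $\Phi_0$ by replacing them with the extensions of Lemma \ref{dynkin} (2), which are globally defined. Let $f$ be a holomorphic coordinate of $X'$ composed with $\Phi_0$. Then $\d_{\bar t}f$ and its derivatives in $t,\bar t$ are $c$--flat with values in $C^3$. The function $Lf$ has zero Taylor series, and $\d_{\bar t}Lf=L\d_{\bar t}f$. By Lemma \ref{dynkin} (1), $Lf$ and its derivatives in $t,\bar t$ are $c$--flat with values in $C^2$. The claim follows with any $A_0<c$.
\end{proof}

\section{A Tauberian estimate for the Cauchy--Riemann equation}\label{taub}

Proposition \ref{finite} doubles the rate of decay of a form, modulo exact forms. We now show that whenever this can be done, it can be done with uniform bounds and with a small loss of domain. We fix $a_0>0$ and consider $a\geq a_0$ and $R\geq R_0$. The large number $R_0$ and the constants $C,c>0$ depend only on $X$ and $a_0$.

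Let $\Theta$ be the curvature of $E$ when its metric is multiplied by $e^{2a\psi}$. By Lemma \ref{metrics}, on $\Omega_{R_0}$ the term $-2a\,i\d\db\psi$ dominates the error in (3), and $i\d\db\psi\geq c\psi^{-3/2}\omega$. In dimension two, negative curvature gives a positive term in the Bochner--Kodaira--Nakano inequality for $(0,1)$--forms, see \cite[Ch. VII]{De}. Thus, for $E$--valued $(0,1)$--forms $f$ with compact support in $\Omega_{R_0}$,
\begin{equation}\label{BK}
ca\int\psi^{-3/2}|f|^2e^{2a\psi}\leq\int\big(|\db f|^2+|\db^*_af|^2\big)e^{2a\psi},
\end{equation}
where $\db_a^*$ is the formal adjoint for this weight. For sections, no condition on the boundary of $\Omega_r$ is needed. To see this we integrate against a closed positive form, as in \cite{BS}.

\begin{lema}\label{carleman}
If $r\geq R_0$ and $v$ is a $C^1$ section of $E$ with $e^{a\psi}v\in L^2(\Omega_r)$, then
$$\int_{\Omega_{r+1/a}}\psi^{-3}|v|^2e^{2a\psi}\leq C\int_{\Omega_r}|\db v|^2e^{2a\psi}.$$
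\end{lema}

\begin{proof}
Using the cutoffs $\theta(2-\psi/j)$, we may assume that $v$ vanishes near $Y$. Let $T=i\d\db(G\circ\psi)$, where $G'(s)=\theta(a(s-r))$. This form is closed and vanishes near the boundary $\{\psi=r\}$. It satisfies $0\leq T\leq Ca\,\omega$, and $T\geq c\psi^{-3/2}\omega$ on $\Omega_{r+1/a}$. Let $\{\cdot,\cdot\}$ be the weighted Hermitian pairing and $\nabla'$ the $(1,0)$--part of its Chern connection. Stokes' formula gives
$$\int-i\{\db v,\db v\}\wedge T=\int i\{\nabla'v,\nabla'v\}\wedge T-\int\{i\Theta v,v\}\wedge T.$$
The first integral on the right is nonnegative, and $-\{i\Theta v,v\}\geq ca\psi^{-3/2}|v|^2e^{2a\psi}\omega$. The bounds on $T$ give the result.
\end{proof}

We now set
$$\ell=Ra^{-1/4},\qquad x=\psi-R,\qquad\|f\|_b^2=\int_{\Omega_R}|f|^2e^{2b(x-\ell)}.$$
For large $R_0$ we have $aR\geq2$ and $a\ell\geq2$.

\begin{prop}\label{estimate}
Let $g$ be a smooth $E$--valued $(0,1)$--form on $\Omega_R$ with $B:=\|g\|_a+\|x^9\db g\|_{2a}<\infty$. Assume that the set $\mathcal V$ of $C^1$ sections $v$ with $\|v\|_a+\|g-\db v\|_{2a}<\infty$ is not empty. Then there is a smooth section $v$ on $\Omega_{R+2\ell}$ such that $h=g-\db v$ satisfies $\db^*_{2a}h=0$ and
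$$\|1_{x>2\ell}\,h\|_{2a}+\|1_{x>2\ell}\,\psi^{-3/2}v\|_a\leq(aR)^CB.$$
\end{prop}

\begin{proof}
Choose $v_j\in\mathcal V$ such that $h_j=g-\db v_j$ is a minimizing sequence for $\|\cdot\|_{2a}$. Since $\mathcal V$ is an affine space, $h_j$ converges in this norm to some $h$, and $\db^*_{2a}h=0$, $\db h=\db g$. In particular $h$ is smooth. By Lemma \ref{carleman}, $v_j$ converges in $L^2_{\rm loc}(\Omega_{R+1/a})$ to a solution $v$ of $\db v=g-h$, which is smooth as well. The same lemma gives
\begin{equation}\label{vj}
\|1_{x>\ell+1/a}\,\psi^{-3/2}v_j\|_a\leq C\big(B+\|1_{x>\ell}\,h_j\|_{2a}\big).
\end{equation}
It is therefore enough to bound $\|h\|_{2a}$.

We first show, by an estimate of Agmon type, that $h$ is concentrated near the boundary. Apply (\ref{BK}), with $2a$ in place of $a$, to $\min(x,p)^9h$, for $p>0$. This is legitimate by approximation, since $\|h\|_{2a}<\infty$ and $d\psi$ is bounded. We get
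$$ca\,\|1_{x<p}\,\psi^{-3/4}x^9h\|_{2a}^2\leq C_1\|1_{x<p}\,x^8h\|_{2a}^2+2B^2.$$
The function $ca\,x^2(R+x)^{-3/2}$ is increasing. It exceeds $2C_1$ at $x_0=C_2R^{3/4}a^{-1/2}$, if $C_2$ and then $R_0$ are large, and we may also assume $x_0\leq\ell$. Absorbing the region $x>x_0$ and letting $p\to\infty$, we find
$$\|1_{x>x_0}\,x^8h\|_{2a}\leq x_0^8\|h\|_{2a}+CB.$$
Since $x_0/\ell=C_2(aR)^{-1/4}$ and $\ell^{-8}\leq(aR)^2$, it follows that
\begin{equation}\label{agmon}
\|1_{x>\ell}\,h\|_{2a}\leq C(aR)^{-2}\|h\|_{2a}+C(aR)^2B.
\end{equation}

Now we use minimality. Let $\theta_1=\theta(a(x-\ell)-1)$. Then $\theta_1v_j\in\mathcal V$, and
$$g-\db(\theta_1v_j)=(1-\theta_1)g+\theta_1h_j-v_j\,\db\theta_1.$$
On the supports of the first and the last term we have $x\leq\ell+2/a$. There $\psi\leq CR$, and the weight of $\|\cdot\|_{2a}$ is at most $e^4$ times that of $\|\cdot\|_a$. Using $|\db\theta_1|\leq Ca$, then (\ref{vj}) with $j\to\infty$, and finally (\ref{agmon}), we obtain
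$$\|h\|_{2a}\leq CaR^{3/2}\big(B+\|1_{x>\ell}\,h\|_{2a}\big)\leq\frac{C}{aR^{1/2}}\|h\|_{2a}+(aR)^CB.$$
For large $R_0$ the first term on the right is absorbed.
\end{proof}

\section{The formal principle for curves of finite Ueda type}\label{fp}

We can now combine the previous sections. The normal bundle is again an arbitrary line bundle of degree zero.

\begin{teor}\label{main}
Let $Y$ be a smooth connected compact curve of genus at least two in a smooth complex surface $X$, with self-intersection zero and finite Ueda type. The following statements are equivalent:
\begin{enumerate}
\item Every formal isomorphism from $(X,Y)$ to any germ $(X',Y')$ converges.
\item $(X,Y)$ satisfies the formal principle.
\item $(X,Y)$ is not exceptional.
\end{enumerate}
\end{teor}

\begin{proof}
Clearly (1) implies (2). Steps 1 and 2 show that (3) implies (1), by an iteration of the kind used by Webster \cite{We} for the Newlander--Nirenberg theorem. Steps 3 and 4 show that (2) implies (3). They follow the sectorial gluing of Martinet and Ramis \cite{MR}, whose counterpart for elliptic curves is in \cite{LTT,LTV}.

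\textbf{1. The Newton step.} Let $X$ be non-exceptional and let $\hat\Phi$ be a formal isomorphism to $X'$. By Remark \ref{cover}, we may assume that $N$ is trivial or non-torsion. Take $\Phi_0$ and $A_0$ from Proposition \ref{gevrey}, and put $a_0=\frac78A_0$. We say that a smooth map $\Phi:\Omega_R\to X'$, with $\d\Phi$ invertible, is of \emph{class} $(A,R)$ if its Beltrami form satisfies
$$|\mu|_{3/2,r}\leq e^{-A(r-R)}\quad\text{for all }r\geq R.$$
Let $\Phi$ be such a map, with $A\geq A_0$ and $R\geq R_0$, and put $a=\frac78A$. We construct a map of class $(\frac32A,R+5\ell)$. In doing so we increase $R_0$, independently of $A$, $R$ and $\Phi$.

The integrability condition gives $|\db\mu|_{1/2,r}\leq Ce^{-2A(r-R)}$. The volume of $\{R<\psi<r\}$ is $O(r^2)$, so for $g=\mu$ we have $B\leq(aR)^C$. By Proposition \ref{finite}, the set $\mathcal V$ is not empty. Let $v$ and $h=\mu-\db v$ be given by Proposition \ref{estimate}.

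We apply interior Schauder estimates, first to the elliptic system $\db h=\db\mu$, $\db^*_{2a}h=0$, and then to $\db v=\mu-h$. We do so on balls of radius $c/a$. On them the weights vary by bounded factors, and the rescaled systems have uniformly bounded coefficients. With $q=e^{-a(r-R-\ell)}$, the result is
$$|h|_{3/2,r}\leq(ar)^Cq^2,\qquad|v|_{5/2,r}\leq(ar)^Cq,\qquad r\geq R+3\ell.$$
For these $r$ we have $r\leq Ca^{1/4}(r-R-\ell)$, and hence
\begin{equation}\label{small}
q\leq e^{-ca^{3/4}r}\leq e^{-c(ar)^{3/4}}.
\end{equation}
Thus, for large $R_0$, any fixed power of $ar$ is at most $q^{-1/20}$.

Let $F(p)$ be the image, under the exponential map of $\omega$, of the real tangent vector with $(1,0)$--part $v(p)$. In our charts $F=\mathrm{id}+v+Q$, where $|Q|_{5/2,r}\leq C|v|_{5/2,r}^2$. By (\ref{small}), $F$ is $C^1$--close to the identity and moves points by much less than $c/a$. So it is a diffeomorphism from $\Omega_{R+4\ell}$ onto its image, and $F(\Omega_r)\supset\Omega_{r+\ell}$ for $r\geq R+4\ell$. By the chain rule, the Beltrami form $\mu'$ of $\Phi\circ F^{-1}$ is given by
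$$\mu'\circ F=(\d F\,\mu-\db F)\big(\overline{\d F}-\overline{\db F}\,\mu\big)^{-1}.$$
The first factor is $h$ plus terms that are at least quadratic in $\mu$, $v$ and $dv$. Hence, for $r\geq R+4\ell$,
$$|\mu'|_{3/2,r+\ell}\leq(ar)^Cq^2\leq q^{9/5}\leq e^{-\frac32A(r-R-\ell)}.$$
Therefore $\Phi\circ F^{-1}$ is of class $(\frac32A,R+5\ell)$.

\textbf{2. The convergence.} For large $R_0$, the map $\Phi_0$ is of class $(A_0,R_0)$. Step 1 gives maps $\Phi_j=\Phi_0\circ G_j$ of class $(A_j,R_j)$, where
$$G_j=F_0^{-1}\circ\cdots\circ F_{j-1}^{-1},\quad A_j=(3/2)^jA_0,\quad R_{j+1}=R_j(1+5a_j^{-1/4}),\quad a_j=\tfrac78A_j.$$
The sequence $R_j$ has a finite limit $R_\infty$. By (\ref{small}), the $C^1$ distance from $F_j^{-1}$ to the identity, at a point $p$, is at most $C\exp(-ca_j^{3/4}\psi(p))$. These bounds are summable. So the differentials of the $G_j$ are uniformly bounded on $\Omega_{R_\infty}$, and $\operatorname{dist}(G_j(p),p)\leq Ce^{-c\psi(p)}$.

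A subsequence of $\Phi_j$ therefore converges locally uniformly on $\Omega_{R_\infty}$ to a map $\Phi$. Since $\db\Phi_j=\d\Phi_j\circ\mu_j\to0$, this map is holomorphic. It differs from $\Phi_0$ by $O(e^{-c\psi})$. By Riemann's theorem it extends across $Y$, and its Taylor series along $Y$ is $\hat\Phi$.

\textbf{3. The automorphisms of the models.} We claim that every formal automorphism $\hat\Psi$ of $X_{k,\lambda,n}$ converges. Two formal retractions onto the curve coincide, because their first difference would be a section of a bundle of negative degree. So $\hat\Psi$ preserves the fibration, over an automorphism of the curve.

Put $W_\a=s_\a^{-k}+\lambda\log s_\a$. The forms $dW_\a$ glue to a closed meromorphic form $dW$. The quotient of the restrictions of $\hat\Psi^*dW$ and $dW$ to the fibres is a global formal function. It is a constant $b\neq0$, since a nonconstant formal function would give, after subtracting a constant and extracting a root, a global formal equation of the curve, and the type would be infinite.

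The closed form $\hat\Psi^*dW-b\,dW$ vanishes on the fibres, so locally it is the differential of a holomorphic function of $z_\a$. Comparing residues gives $\lambda=b\lambda$. If we write the fibre component of $\hat\Psi$ as $s_\a e^{\sigma}$, we get
$$e^{-k\sigma}+\lambda s_\a^k\sigma=b+s_\a^kf(z_\a),$$
with $f$ holomorphic. By the implicit function theorem, $\sigma$ converges.

\textbf{4. The exceptional case.} Let $X$ be exceptional, and let $\tilde X_0$ be the model of $\tilde X$. By Step 3, the formal action of the deck group on $\tilde X_0$ converges. The quotient $X_0$ is formally isomorphic to $X$, and its formal automorphisms converge, since they lift to $\tilde X_0$. We construct a germ $X_1$ that is formally, but not analytically, isomorphic to $X_0$. Then $X$ is not biholomorphic to both, and (2) fails.

Let $s=\sum\theta_\a s_\a$ on $\tilde X_0$, for a partition of unity on $\tilde Y$. To first order, the deck group multiplies $s$ by a faithful character. Hence, for small $\epsilon$, the sector $\Sigma=\{|\arg s|<2\epsilon\}$ embeds in $X_0$. By (\ref{model}), the fields $e^{-W_\a}\d/\d W_\a$, tangent to the fibres, glue to a holomorphic vector field $V$ on $\Sigma$. It is $O(e^{-c|s|^{-k}})$, with all its derivatives.

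Let $F(p)$ be the image of $p$ under the flow of $V$ at time $\theta(\arg s(p)/\epsilon)$, and let $J$ be the complex structure of $X_0$. Define $J_1=F^*J$ on $\Sigma$ and $J_1=J$ elsewhere. Since $F$ is holomorphic near the sides of $\Sigma$, the structure $J_1$ is smooth and integrable, and it agrees with $J$ to infinite order along $Y$. By the Newlander--Nirenberg theorem it defines a germ $(X_1,Y)$. The Taylor series of the identity is a formal isomorphism $\iota$ from $X_1$ to $X_0$.

Suppose that $X_1$ and $X_0$ were biholomorphic. Formal automorphisms of $X_0$ converge, so $\iota$ would converge to a biholomorphism $\Psi$, infinitely tangent to the identity. Restrict $f=s_\a\circ\Psi$ to one fibre. It is holomorphic in $s_\a$ for $\epsilon<\arg s<2\pi$. The holomorphic function $f\circ F^{-1}$ continues it across $\Sigma$, and equals $f\circ\exp(-V)$ on the other side. We obtain a function asymptotic to $s_\a$ on a sector of opening larger than $2\pi$, whose determinations differ by $O(e^{-c|s_\a|^{-k}})$. By (B) it equals $s_\a$. Hence $\exp(-V)$ is the identity on an open part of the fibre. This is absurd, because it changes $e^{W_\a}$ into $e^{W_\a}-1$.
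\end{proof}

Exceptional neighborhoods can often be ruled out at finite order.

\begin{coro}
Let $(X,Y)$ be as in Theorem \ref{main}. Every formal isomorphism from $(X,Y)$ to another germ converges in each of the following cases:
\begin{enumerate}
\item $N$ is not torsion.
\item The sequence $0\to TY\to TX|_Y\to N\to0$ does not split.
\item $N$ is trivial, and the complex line spanned by the Ueda class meets the image of $H^1(Y,\Z)$ in $H^1(Y,\OO)$ only at $0$.
\end{enumerate}
\end{coro}

\begin{proof}
If $X$ is exceptional, $N$ is torsion. The fibration of the model splits the sequence over $\tilde Y$, and hence over $Y$ by averaging. If moreover $N$ is trivial, the Ueda class is a multiple of the integral class $n$.
\end{proof}

\begin{nota}
For a fixed curve and trivial normal bundle, the exceptional formal classes form countably many families with one parameter $\lambda$, whereas there are infinitely many independent formal invariants \cite{Th}. Outside these families, Theorem \ref{main} shows that Thom's formal classification is also the analytic classification.
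\end{nota}

\end{document}
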